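\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1.02in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,xcolor}
\usepackage[colorlinks=true,linkcolor=blue!45!black,citecolor=blue!45!black,urlcolor=blue!45!black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Poi}{\operatorname{Pois}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\tv}[1]{\lVert #1\rVert_{\mathrm{TV}}}
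\newcommand{\fed}{\,\Vert\,}
\newcommand{\MP}{M\'ezard--Parisi}
\title{Local algorithms reach the clustering threshold\\ in diluted models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that local algorithms reach the clustering threshold of diluted
models with a finite alphabet, including the antiferromagnetic Potts
model on random uniform hypergraphs. More precisely, every
non-reconstructible Markov field on a Galton--Watson tree is a weak limit
of outputs of local algorithms. For random coloring and random $K$-sat,
non-reconstruction gives a polynomial-time algorithm that finds an exact
solution. The proof rests on an amplification theorem. If a local
algorithm produces given local statistics with probability
$e^{-\epsilon N}$, then another one produces them with high probability,
up to an error $O(\epsilon^{1/4})$ that does not depend on the radius of
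the algorithm.
\end{abstract}

\section{Introduction}\label{sec:intro}

In this paper, we show that non-reconstruction on the tree implies an
efficient algorithm on the random graph. The result holds at fixed
degree, arity and alphabet size, for hard and soft constraints, and it
requires no symmetry or convexity of the interaction. For the
antiferromagnetic Potts model, it gives a linear-time algorithm that
reproduces the local statistics of the paramagnetic state at every degree
below the clustering threshold. For proper colorings, a further
polynomial-time step removes all monochromatic edges.

The free energy of the Potts antiferromagnet is now given at every
positive temperature by the \MP\ formula \cite{MPnew,MPPotts}. The cavity
method that predicted this formula also makes a prediction about
algorithms \cite{KMRSZ,ZK}. Up to the clustering, or dynamical,
transition, the Gibbs measure consists of one state, and a local procedure
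should be able to find it. The transition is located at the threshold of
the reconstruction problem on the tree \cite{MM}.

The difficulty in proving this prediction is that non-reconstruction
concerns typical boundary conditions only. It controls a system that is
already in equilibrium. An algorithm must reach equilibrium from scratch,
and it makes small errors on the way. An update of radius $L$ can spread
one error over exponentially many sites, which is more than the decay of
correlations can compensate.

Let us describe how we avoid estimating the growth of these errors. We
consider the algorithm that inserts the edges one at a time and resamples
a ball around each new edge. By reversing time, we show that it succeeds
with probability at least $e^{-\epsilon N}$, where $\epsilon$ is
controlled by the information that the boundary of the ball carries about
its center. We then prove that such a bound suffices for any local
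algorithm, whatever its radius. A large deviation of small cost gives an
approximate solution of the dynamic cavity equation. We make this
solution exact by letting a small fraction of the vertices abandon their
own constraints and send messages that cancel the statistical errors of
the others. Every vertex then receives messages with exactly the intended
law, so no error propagates.

Section~\ref{sec:model} states the results. Section~\ref{sec:amplify}
proves the amplification theorem, and Section~\ref{sec:insert} applies it
to prove the main theorem. Section~\ref{sec:exact} passes from
approximate to exact solutions and derives the explicit consequences.
Among them is an algorithm that $3$-colors the random $5$-regular graph,
for which we use the recent non-reconstruction theorem of \cite{OAI}.

\paragraph{Related work.}

The clustering transition was described by Krz\k{a}ka\l a, Montanari,
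Ricci-Tersenghi, Semerjian, and Zdeborov\'a \cite{KMRSZ} and, for
colorings, by Zdeborov\'a and Krz\k{a}ka\l a \cite{ZK}. Montanari and
Semerjian \cite{MS} related point-to-set correlations to the relaxation
of the dynamics started in equilibrium. Achlioptas and Coja-Oghlan
\cite{AC} proved that the solution space shatters near the density at
which the known algorithms stop working, when the number of colors $q$ or
the arity $K$ is large.

In that limit, algorithms are known to reach the clustering threshold to
leading order. Achlioptas and Molloy \cite{AMol} color random graphs of
mean degree up to $q\log q-3q/2$, and Coja-Oghlan \cite{CO} solves random
$K$-sat up to clause density $(1-o_K(1))2^K\log K/K$. The general-purpose
methods based on decimation or diffusion are predicted to fail strictly
below the threshold in many models \cite{RS,GDKZ}. Limits on local and
low-degree algorithms were proved in \cite{GS,RV,BH}. Budzynski,
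Ricci-Tersenghi, and Semerjian \cite{BRS} proposed to improve algorithms
by biasing the measure so as to delay clustering.
Corollary~\ref{cor:char} shows that, with hidden variables allowed, this
describes the power of local algorithms exactly. The related question of
which Markov fields on trees are factors of i.i.d.\ variables is
discussed by Lyons \cite{Lyons}; see \cite{NSZ} for the Ising model.

Several ingredients of our proof have earlier versions. Inserting
constraints one at a time was studied numerically by Krz\k{a}ka\l a and
Kurchan \cite{KK}, and rigorously in the uniqueness regime by Efthymiou
\cite{Eft}. Our comparison of forward and backward paths is an instance
of the identity of Crooks \cite{Crooks}, combined with planting as in
\cite{AC}. The counting formula in Section~\ref{sec:count} is that of
\cite{Bowen,BC}. For the dynamic cavity equation we refer to \cite{KM},
and for causal conditioning to \cite{Kramer}. Section~\ref{sec:exact}
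combines the rearrangements of \cite{Sem} with a small-set argument of
the kind used in \cite{Luczak}. The main new step is the exact correction
in Lemma~\ref{lem:correct}.

\section{Models and main results}\label{sec:model}

\subsection{Markov fields on Galton--Watson trees}\label{sec:trees}

We treat variables and clauses alike, as vertices of a factor graph, and
we put the spins on the edges. Let $\cS$ be a finite or countable set of
types. A vertex of type $s$ has $d_s<\infty$ numbered half-edges, called
ports, and its port $i$ has a class $c(s,i)$. The classes come in pairs
$\{c,\bar c\}$ with $c\ne\bar c$, and an edge joins a port of class $c$
to a port of class $\bar c$. We single out one class in each pair, and
call the endpoint that holds this class the owner of the edge.

We fix probabilities $\lambda_s>0$ such that $\sum_s\lambda_sd_s<\infty$
and
\[
 \kappa_c:=\sum_{(s,i):\,c(s,i)=c}\lambda_s
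 \qquad\text{satisfies}\qquad \kappa_c=\kappa_{\bar c}>0 .
\]
The random tree $T$ has a root $o$ whose type has law $\lambda$. To each
free port of class $c$ we attach, independently, a new vertex of type $s$
through its port $i$. The pair $(s,i)$ is chosen among those of class
$\bar c$ with probability $\lambda_s/\kappa_c$. The subtree grown from a
port is called a \emph{branch}. The tree $T$ is unimodular, so it
satisfies the mass transport principle \cite{AL}. We write $B_r$ for the
ball of radius $r$ around $o$, with its types and port numbers.

When $\cS$ is finite, the configuration model $G_N$ has $N$ vertices with
prescribed types, whose proportions tend to $\lambda$. There are equally
many ports of classes $c$ and $\bar c$, and they are matched uniformly at
random. We allow $N$ to tend to infinity along a subsequence. The graphs
$G_N$ converge locally in probability to $T$.

\begin{definition}[Markov field]\label{def:field}
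Let $\cA$ be a finite alphabet. Suppose that each vertex $v$ has a law
$\mu_v$ for the spins in $\cA$ on its edges, which is a measurable
function of the tree rooted at $v$. Suppose also that the two endpoints
of each edge $e$ give it the same marginal $\pi_e$. The \emph{Markov
field} $x=(x_e)$ has, conditionally on $T$, the marginals $\mu_v$, and
the two sides of every edge are independent given its spin.
\end{definition}

We measure the distance between edges from their midpoints, and let
$\partial_Le$ be the set of edges at distance $L$ from $e$. Writing $I_T$
for mutual information with the tree held fixed, we set
\begin{equation}\label{eq:epsL}
 \epsilon_L=\E\sum_{e\ni o}I_T\bigl(x_e;(x_f)_{f\in\partial_Le}\bigr).
\end{equation}
The field is \emph{non-reconstructible} if $\epsilon_L\to0$. Each term
decreases with $L$ and is at most $\log|\cA|$, so this is the same as
almost sure convergence of the terms to zero.

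\subsection{Local algorithms}

\begin{definition}[Local algorithm]\label{def:local}
A \emph{local algorithm} gives the vertices i.i.d.\ seeds from a finite
set. It assigns to each edge a spin determined by the port of its owner
and by the types, port numbers and seeds within a fixed distance of the
owner. This distance is the radius of the algorithm. A random assignment
of spins on $T$ is \emph{attainable} if, for all $r\ge1$ and $\delta>0$,
some local algorithm reproduces the joint law of $B_r$ and its spins to
within $\delta$ in total variation.
\end{definition}

On a finite graph, we run the algorithm by unfolding each neighborhood
into the tree of non-backtracking walks. We denote by $\rho_N^r$ the
empirical law of the unfolded balls of radius $r$ with their output
spins. On any sequence of graphs that converges locally in probability to
$T$, the law $\rho_N^r$ converges in probability to the corresponding law
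on $T$. At the cost of an arbitrarily small error, we may take the seed
probabilities to be dyadic, and use a default spin outside a finite list
of neighborhoods. The algorithm then runs in linear time.

\begin{theorem}[Non-reconstruction implies attainability]\label{thm:main}
Every non-reconstructible Markov field on $T$ is attainable.
\end{theorem}

If we allow hidden variables, the condition is also necessary.

\begin{corollary}[Characterization of local algorithms]\label{cor:char}
Let $\cS$ be finite. A random assignment of spins on $T$ is attainable if
and only if it is a limit, in law on every ball, of assignments of the
form $(\varphi(x_e))_e$. Here $x$ is a non-reconstructible Markov field
with some finite alphabet, and $\varphi$ maps this alphabet to $\cA$.
\end{corollary}

Our main tool is the following statement. Its error bound does not
involve the radius of the algorithm, the size of its seeds, or the number
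of types.

\begin{theorem}[Amplification]\label{thm:amplify}
Let $\cS$ be finite, with all degrees at most $\Delta$, where
$\Delta\ge2$. Let $\epsilon>0$, and let $\rho$ be a law on balls of
radius $r$ with spins. Suppose that some local algorithm on $G_N$
satisfies
\begin{equation}\label{eq:lucky}
 \liminf_{N\to\infty}\frac1N\log\Prob\bigl(\tv{\rho_N^r-\rho}\le\delta\bigr)
 \ge-\epsilon\qquad\text{for every }\delta>0 .
\end{equation}
Then there is a local algorithm on $T$ under which the law of $B_r$ and
its spins is within $3\Delta^{r+2}\epsilon^{1/4}$ of $\rho$ in total
variation.
\end{theorem}

\subsection{The Potts model and $K$-sat on random hypergraphs}
\label{sec:potts}

We now consider $N$ variables with values in $[q]$, and clauses that each
contain $K\ge2$ distinct variables. In the Poisson model, there are
$\Poi(dN/K)$ independent uniform clauses. In the regular model, the
clauses form a uniform simple $d$-regular hypergraph. After we number the
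ports at random, the factor graph converges locally to a tree as in
Section~\ref{sec:trees}. It has one pair of classes, and the type of a
variable is its degree.

In the Potts field at inverse temperature $\beta\in[0,\infty]$, all edges
at a variable carry the same uniform color, and the colors at a clause
have law proportional to
\[
 \psi(a_1,\ldots,a_K)=1-(1-e^{-\beta})\one\{a_1=\cdots=a_K\}.
\]
This is the usual broadcast process, and $\epsilon_L\to0$ is the usual
non-reconstruction condition. On a regular tree, it does not matter
whether the root has $d$ or $d-1$ clauses, because the branches are
independent given the color of the root. In the Poisson model, deleting
clauses only removes information. The non-reconstructible mean degrees
therefore form an interval, whose right endpoint is the \emph{clustering
threshold}. Theorem~\ref{thm:main} applies on the whole interval.

At $\beta=\infty$, we call this model $q$-coloring. In $K$-sat we have
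$q=2$, and each clause $f$ forbids one uniformly chosen assignment of its
variables, which we include in its type. In both cases, $\psi_f$ denotes
the indicator that $f$ is satisfied. The belief propagation equations on
the tree are
\begin{equation}\label{eq:BP}
 m_{v\to e}(a)\propto\prod_{f\ni v,\ f\ne e}\widehat m_{f\to v}(a),
 \qquad
 \widehat m_{f\to v}(a)=\sum_{\boldsymbol a\in[q]^f:\,a_v=a}
   \psi_f(\boldsymbol a)\prod_{w\in f\setminus v}m_{w\to f}(a_w).
\end{equation}
For coloring, we use the uniform solution. For $K$-sat, we allow any
solution in which $m_{v\to e}$ is a probability vector with positive
coordinates, given by a measurable function of the branch at $v$ that
points away from $e$. A solution defines a Markov field, which we call
the \emph{cavity field}. The value $\sigma_v$ of a variable has law
proportional to $\prod_{f\ni v}\widehat m_{f\to v}$, and the values at a
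clause have law proportional to $\psi_f\prod_{w\in f}m_{w\to f}$.

\begin{theorem}[Exact solutions up to the clustering threshold]
\label{thm:exact}
Consider $q$-coloring with $q,K\ge2$ and $(q,K)\ne(2,2)$, or $K$-sat with
$K\ge3$, in the Poisson or the regular model. If the cavity field is
non-reconstructible, then a randomized polynomial-time algorithm finds an
assignment satisfying all clauses, with probability tending to one.
\end{theorem}

For orientation, the numerical values of the clustering threshold in
\cite{KMRSZ,ZK} are mean degree $8.35$ for $4$-coloring of graphs and
clause density $9.38$ for $4$-sat. The predicted satisfiability
thresholds are $8.90$ and $9.93$. Proved bounds on reconstruction give
the following consequences.

\begin{corollary}\label{cor:explicit}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},itemsep=2pt]
\item Let $\gamma<1-\log2$, and let $q$ be large. If
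$d\le q(\log q+\log\log q+\gamma)$, then a polynomial-time algorithm
properly $q$-colors the random $d$-regular graph with high probability.
\item The random $5$-regular graph is $3$-colorable with high
probability, and a polynomial-time algorithm finds a coloring.
\item There is a constant $C$ such that, for all large $d$, a local
algorithm finds an independent set of expected density at least
\[
 \frac{\log d+\log\log d-\log\log\log d-C}{d}
\]
in every $d$-regular graph of sufficiently large girth.
\end{enumerate}
\end{corollary}

The three parts use the non-reconstruction theorems of Sly \cite{Sly}, of
the preprint \cite{OAI}, and of Bhatnagar, Sly, and Tetali \cite{BST},
respectively. To our knowledge, the $3$-colorability in (ii) was
previously proved only under an unverified hypothesis on the maximum of
an explicit function \cite{Diaz}. The classical bounds in the setting of
(iii) are $(\log d+O(1))/d$; see \cite{Shearer,LW}. The leading term
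cannot be improved by local algorithms \cite{RV}.

\begin{remark}[Scope]
Theorem~\ref{thm:main} concerns local statistics. It does not assert that
the field is exactly a factor of i.i.d.\ variables, or that the output is
close to the Gibbs measure of the finite graph in total variation. Nor do
we claim that the clustering threshold of one particular field is a
barrier for finding solutions, since another field supported on solutions
may cluster later \cite{BRS}. The algorithm uses a finite table that
depends on the model but not on $N$. We obtain this table by compactness
and give no useful bound on its size.
\end{remark}

\section{Amplification and the dynamic cavity equation}\label{sec:amplify}

Throughout this section, $\cS$ is finite and all degrees are at most
$\Delta$. Sums over $c$ include both members of each pair, so
$\sum_c\kappa_c\le\Delta$.

\subsection{Protocols and responses}

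A \emph{protocol} has $R$ rounds and a finite set of messages. Each
vertex has an independent seed $u$ with a law $\nu$ of full support on a
finite set. In each round, it sends one message through each port. The
message is a function of its type, its seed, and the messages it received
in earlier rounds. At a given port, we write $a=(a_1,\ldots,a_R)$ for the
messages received and $b=(b_1,\ldots,b_R)$ for the messages sent. The
\emph{record} of a vertex is $\omega=(s,u,a^1,\ldots,a^{d_s})$. It
determines the sequences $b^1,\ldots,b^{d_s}$ sent by the vertex.

Consider a random device that returns $a_\ell$ in round $\ell$, having
seen only $b_{<\ell}$. Its \emph{response} $p(a\fed b)$ is the
probability that it returns $a$ when it is fed the fixed sequence $b$.
Responses are exactly the products of probability kernels
\begin{equation}\label{eq:response}
 p(a\fed b)=\prod_{\ell=1}^Rp(a_\ell\mid a_{<\ell},b_{<\ell}).
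\end{equation}
We write $p(a_{\le\ell}\fed b)$ for the product of the first $\ell$
factors, which depends on $b$ only through $b_{<\ell}$.

Suppose that independent devices are connected to each other. By
induction on the round, they exchange given messages if and only if each
device returns its prescribed outputs when fed its prescribed inputs.
These events are independent, so their probabilities multiply. In
particular, let $p=(p_c)$ be a family of responses, and let each port of
class $c$ at a vertex face an independent device with response $p_c$. The
record then has law
\begin{equation}\label{eq:Pp}
 P^p(\omega)=\lambda_s\,\nu(u)\prod_{i=1}^{d_s}p_{c(s,i)}(a^i\fed b^i).
\end{equation}

Next, choose $(s,i)$ of class $c$ with probability $\lambda_s/\kappa_c$,
and connect all ports except $i$ to such devices. Seen through port $i$,
this system is itself a device, and we denote its response by
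$\widetilde p_c(b\fed a)$. The \emph{dynamic cavity equation} is
$\widetilde p_c=p_{\bar c}$. To measure its failure, we use the
probability laws
\[
 E_c(a,b)=p_c(a\fed b)\,p_{\bar c}(b\fed a),\qquad
 \widetilde E_c(a,b)=p_c(a\fed b)\,\widetilde p_c(b\fed a),
\]
and define
\begin{equation}\label{eq:tau}
 \tau(p)=\sum_c\kappa_c\tv{E_c-\widetilde E_c}.
\end{equation}
A law $Q$ on records whose type marginal is $\lambda$ has port marginals
\[
 Q_c(a,b)=\frac1{\kappa_c}\,\E_Q\sum_{i=1}^{d_s}
     \one\{c(s,i)=c,\ a^i=a,\ b^i=b\}.
\]
With this notation, $\widetilde E_c=(P^p)_c$.

\subsection{Correcting an approximate solution}

\begin{lemma}[Exact correction]\label{lem:correct}
Suppose that $\tau(p)\le\eta^2$ for some $0<\eta<1$. There is a new
protocol, in which each vertex follows the original protocol until it
possibly \emph{withdraws}, with the following properties on $T$.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=2pt]
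\item The branch attached to a port of class $c$ has response exactly
$p_c$, after averaging over its types and seeds.
\item The root withdraws with probability at most $2\eta$. Its record can
be coupled with a sample from $P^p$ so that they agree unless it
withdraws.
\end{enumerate}
\end{lemma}

\begin{proof}
Before the first round, each vertex withdraws independently with
probability $\eta$. In round $\ell$, a vertex that has not withdrawn
computes the messages of the original protocol. Before sending them, it
checks at each port, with $c$ the class of that port, whether
\begin{equation}\label{eq:test}
 (1-\eta)\,\widetilde p_c(b_{\le\ell}\fed a)\le p_{\bar c}(b_{\le\ell}\fed a).
\end{equation}
This uses only the messages $a_{<\ell}$ already received. If every check
passes, the vertex sends these messages and we call it \emph{active} in
round $\ell$. Otherwise it withdraws for this and all later rounds.

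To define the messages of a withdrawn vertex, consider the system that
defines $\widetilde p_c$, now with these withdrawal rules. Let
$\alpha_c(b_{\le\ell}\fed a)$ be the probability that the vertex, when
fed $a$, is active in round $\ell$ and has sent $b_{\le\ell}$. This does
not depend on what withdrawn vertices do, and it depends on $a$ only
through $a_{<\ell}$. It is at most the left side of \eqref{eq:test}, and
it vanishes when \eqref{eq:test} fails. Hence
\begin{equation}\label{eq:deficit}
 g_c(b_{\le\ell}\fed a):=p_{\bar c}(b_{\le\ell}\fed a)
      -\alpha_c(b_{\le\ell}\fed a)\ge0 .
\end{equation}
Through a port of class $c$ with history $(a_{<\ell},b_{<\ell})$, a
withdrawn vertex sends $b_\ell$ with probability proportional to
$g_c(b_{\le\ell}\fed a)$. It uses fresh randomness for this, and sends a
default message if all the weights vanish. Only finitely many
distributions occur, so the extra randomness fits in a finite seed.

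We prove (a) by induction on the round. Suppose that all branches have
the stated responses through round $\ell-1$. Consider a branch whose
first vertex is attached through its port of class $c$, and feed it a
fixed sequence $a$. By the induction hypothesis, it sends $b_{<\ell}$
with probability
\[
 p_{\bar c}(b_{<\ell}\fed a)=\sum_{b_\ell}p_{\bar c}(b_{\le\ell}\fed a).
\]
The behavior of its first vertex through round $\ell$ involves the other
branches at that vertex only through round $\ell-1$. These branches are
independent and, up to that round, have the responses $p$. Thus the
vertex is active in round $\ell$ and sends $b_{\le\ell}$ with probability
$\alpha_c(b_{\le\ell}\fed a)$. By subtraction, it sends $b_{<\ell}$ and
is not active in round $\ell$ with probability
$\sum_{b_\ell}g_c(b_{\le\ell}\fed a)$. This is the normalizing constant
in the rule for withdrawn vertices. The total probability of sending
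$b_{\le\ell}$ is therefore $\alpha_c+g_c=p_{\bar c}$, which completes the
induction.

For (b), let a second copy of the root, with the same type and original
seed, run the original protocol against the same branches. By (a), its
record has law $P^p$. The two runs agree until the root withdraws. Let
$F_c$ be the set of pairs $(a,b)$ for which \eqref{eq:test} fails in some
round. We split $F_c$ according to the first such round $\ell$ and the
history $(a_{<\ell},b_{\le\ell})$. The probabilities of this history
under $E_c$ and $\widetilde E_c$ are
\[
 p_c(a_{<\ell}\fed b)\,p_{\bar c}(b_{\le\ell}\fed a)
 \qquad\text{and}\qquad
 p_c(a_{<\ell}\fed b)\,\widetilde p_c(b_{\le\ell}\fed a).
\]
Since the check fails, summing gives
$E_c(F_c)\le(1-\eta)\widetilde E_c(F_c)$, and hence
$\eta\widetilde E_c(F_c)\le\tv{E_c-\widetilde E_c}$. By a union bound
over its ports, the root withdraws with probability at most
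\[
 \eta+\sum_c\kappa_c\widetilde E_c(F_c)\le\eta+\tau(p)/\eta\le2\eta .
 \qedhere
\]
\end{proof}

The initial withdrawal is what makes this bound independent of $R$. If we
corrected each round separately, we would pay the sum of $R$ errors. The
vertices that withdraw at the start form one reserve that serves all the
rounds.

\subsection{Approximate solutions from large deviations}\label{sec:count}

For a law $Q$ on records, we define
\begin{equation}\label{eq:rate}
 \cI(Q)=-H_Q(\omega\mid s)-\E_Q\log\nu(u)+\frac12\sum_c\kappa_cH(Q_c),
\end{equation}
where $H$ denotes Shannon entropy. We call $Q$ \emph{symmetric} if
$Q_{\bar c}(a,b)=Q_c(b,a)$ for all $c$.

Let us run the protocol on $G_N$. The empirical law $\widehat Q_N$ of the
records is symmetric, and
\begin{equation}\label{eq:count}
 \Prob(\widehat Q_N=Q)\le\exp\bigl(-N\cI(Q)+O(\log N)\bigr).
\end{equation}
Here $\kappa_c$ and $Q_c$ are computed with the type proportions of
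$G_N$. To see this, note that at most $e^{NH_Q(\omega\mid s)}$ arrays of
records have empirical law $Q$. A given array occurs if and only if the
seeds are the prescribed ones and each port with messages $(a,b)$ is
matched to a port with messages $(b,a)$. The seeds have probability
$e^{N\E_Q\log\nu(u)}$. For each pair $\{c,\bar c\}$, the matching has the
required property with probability
\[
 \frac{\prod_{a,b}\bigl(N\kappa_cQ_c(a,b)\bigr)!}{(N\kappa_c)!}
 =\exp\bigl(-N\kappa_cH(Q_c)+O(\log N)\bigr).
\]
Multiplying these estimates gives \eqref{eq:count}.

\begin{lemma}\label{lem:entropy}
Let $Q$ be symmetric, with type marginal $\lambda$ and
$\cI(Q)\le\epsilon$. Then there is a family of responses $p$ such that
\[
 \tv{Q-P^p}\le\sqrt\epsilon,\qquad \tau(p)\le2\Delta\sqrt\epsilon .
\]
\end{lemma}

\begin{proof}
We define $p_c$ by \eqref{eq:response} with the kernels
$Q_c(a_\ell\mid a_{<\ell},b_{<\ell})$, chosen arbitrarily on histories of
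probability zero. By symmetry, the kernels of $p_{\bar c}(b\fed a)$ are
$Q_c(b_\ell\mid a_{<\ell},b_{<\ell})$. The chain rule for relative
entropy gives
\[
 J_c:=\KL(Q_c\,|\,E_c)
   =\sum_{\ell=1}^RI_{Q_c}(a_\ell;b_\ell\mid a_{<\ell},b_{<\ell}).
\]
Let $J=\sum_c\kappa_cJ_c$ and $D=\KL(Q\,|\,P^p)$. By \eqref{eq:Pp},
\[
 D=-H_Q(\omega\mid s)-\E_Q\log\nu(u)
    +\sum_c\kappa_c\sum_\ell H_{Q_c}(a_\ell\mid a_{<\ell},b_{<\ell}).
\]
The inner sums for $c$ and $\bar c$ add up to $H(Q_c)+J_c$. Comparing
with \eqref{eq:rate}, we obtain
\begin{equation}\label{eq:DJ}
 D=\cI(Q)+J/2 .
\end{equation}

We claim that $D\ge J$. Let $\omega_{<\ell}$ consist of the type, the
seed, and all messages received before round $\ell$. We expand $D$ by the
chain rule over the rounds and drop the nonnegative term coming from the
seed. Under $P^p$, the messages received in round $\ell$ are independent
given $\omega_{<\ell}$. Relative entropy with respect to a product
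measure is at least the sum of the relative entropies of the marginals.
Therefore
\[
 D\ge\sum_\ell\E_Q\sum_{i=1}^{d_s}
   \KL\Bigl(Q(a^i_\ell\in\cdot\mid\omega_{<\ell})\,\Big|\,
      p_{c(s,i)}(\,\cdot\mid a^i_{<\ell},b^i_{<\ell})\Bigr).
\]
Give a pair $(\omega,i)$ with $c(s,i)=c$ the probability
$Q(\omega)/\kappa_c$. The contribution of class $c$ and round $\ell$ to
the last sum is then
\[
 \kappa_c\,I\bigl(a^i_\ell;(\omega_{<\ell},i)\mid
                       a^i_{<\ell},b^i_{<\ell}\bigr).
\]
Since $b^i_\ell$ is a function of $(\omega_{<\ell},i)$, this is at least
$\kappa_cI_{Q_c}(a_\ell;b_\ell\mid a_{<\ell},b_{<\ell})$. The claim
follows, and \eqref{eq:DJ} now gives $J\le D\le2\epsilon$.

Pinsker's inequality gives $\tv{Q-P^p}\le\sqrt\epsilon$. A record has at
most $\Delta$ ports, so
$\sum_c\kappa_c\tv{Q_c-\widetilde E_c}\le\Delta\sqrt\epsilon$. By
Pinsker's inequality and Cauchy--Schwarz,
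\[
 \sum_c\kappa_c\tv{Q_c-E_c}\le\sum_c\kappa_c\sqrt{J_c/2}
   \le\sqrt{\Delta J/2}\le\Delta\sqrt\epsilon .
\]
Adding the last two bounds proves the estimate for $\tau(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amplify}]
We may assume that $\eta:=\Delta\epsilon^{1/4}<1$. We implement the given
algorithm by a protocol with two stages. First, the vertices forward
types, port numbers and seeds until each owner can compute the spins of
its edges. Then, for $r$ more rounds, they forward types, port numbers
and these spins. The record of a vertex determines its unfolded ball of
radius $r$ with spins, which we denote by $\Phi(\omega)$. Thus $\rho_N^r$
is the image of $\widehat Q_N$ under $\Phi$.

There are polynomially many possible values of $\widehat Q_N$, and $\cI$
is continuous. We combine \eqref{eq:lucky} with \eqref{eq:count} and take
limit points, first as $N\to\infty$ and then as $\delta\to0$. This gives
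a symmetric law $Q$ with type marginal $\lambda$ and $\cI(Q)\le\epsilon$,
whose image under $\Phi$ is $\rho$. Lemma~\ref{lem:entropy} gives a
family $p$ with $\tau(p)\le2\Delta\sqrt\epsilon\le\eta^2$, to which we
apply Lemma~\ref{lem:correct}.

In the corrected protocol, an owner that never withdraws outputs the
spins it computed after the first stage. The other owners output a
default spin. This is a local algorithm. If no vertex of $B_r$ withdraws,
then the second stage reports $B_r$ and its output spins correctly to the
root, so they are equal to $\Phi(\omega_o)$. By mass transport, the
expected number of vertices of $B_r$ that withdraw is
\[
 \E\bigl[|B_r|\,\one\{o\text{ withdraws}\}\bigr]\le2\eta\Delta^{r+1}.
\]
Outside an event of this probability, $\omega_o$ also agrees with a
sample from $P^p$. The total error is at most
$2\eta\Delta^{r+1}+\sqrt\epsilon\le3\Delta^{r+2}\epsilon^{1/4}$.
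\end{proof}

\section{Inserting the edges one at a time}\label{sec:insert}

We now verify \eqref{eq:lucky} for Markov fields.

\begin{proposition}\label{prop:lucky}
Let $\cS$ be finite, and suppose that $\mu_v=\mu_s$ depends only on the
type of $v$. Let $\rho$ be the law of $B_r$ and its spins under this
field. If $\epsilon>\epsilon_L$ for some $L\ge1$, then \eqref{eq:lucky}
holds for some local algorithm and some sequence $G_N$.
\end{proposition}

Under this assumption, the marginal of an edge depends only on its pair
of classes, and we also write it as $\pi_c=\pi_{\bar c}$. Let $\pi_*$ be
the smallest positive probability in these marginals.

\subsection{The forward and backward processes}

In this section, a configuration $x$ assigns a spin to every port, and
$x_v$ is the vector of spins at the ports of $v$. For a set $H$ of edges
of $G=G_N$, we define the weight
\begin{equation}\label{eq:weight}
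 w_H(x)=\prod_v\mu_v(x_v)\prod_{e=\{h,h'\}\in H}
       \frac{\one\{x_h=x_{h'}\}}{\pi_e(x_h)},
\end{equation}
which is zero whenever the first product is zero.

We give the edges independent uniform times in $\{1,\ldots,M\}$. An edge
is \emph{usable} if no other edge within distance $2L$ has the same time.
Each edge is unusable with probability $O(1/M)$, with a constant
depending on $L$ and the degrees. We list the usable edges as
$e_1,\ldots,e_n$ in order of time, and put $H_j=\{e_1,\ldots,e_j\}$. The
block $\Lambda_j$ consists of the vertices at distance less than $L$ from
an endpoint of $e_j$ in the graph with edge set $H_{j-1}$. Blocks with
the same time are disjoint and nonadjacent, so the order of ties will not
matter.

The \emph{forward process} starts from $x^0$ with the product law
$w_{H_0}$. It obtains $x^j$ from $x^{j-1}$ by resampling the ports of the
vertices in $\Lambda_j$, with probabilities proportional to the product
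of those factors of $w_{H_j}$ that involve them. If this product vanishes
identically, it changes nothing. Each edge finally receives the spin of
$x^n$ at the port of its owner. There are $M$ rounds of local updates,
and only finitely many distributions are sampled. The forward process
therefore defines a local algorithm of some radius $R_0=O(ML)$. It agrees
with the unfolded version of this algorithm at every owner whose ball of
radius $R_0$ is a tree. We write $\Prob$ for the joint law of the graph,
the times, and the path $x^0,\ldots,x^n$.

The \emph{backward process} starts from a planted pair. We choose
integers $N_{s,y}$, indexed by the pairs with $\mu_s(y)>0$, such that
$N_{s,y}/N\to\lambda_s\mu_s(y)$. We require that, for every class $c$ and
spin $a$, they give equally many ports with spin $a$ in the classes $c$
and $\bar c$. These are homogeneous linear equations with integer
coefficients, and the limiting proportions are a positive solution.
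Rational solutions are dense among the real ones, so such integers exist
along a sequence $N\to\infty$. This fixes the sequence $G_N$.

Let $x$ be uniform among the configurations in which $N_{s,y}$ vertices
of type $s$ have spins $y$, and let $G$ be uniform among the matchings
that join equal spins. We choose the times independently and set $x^n=x$.
For $j=n,\ldots,1$, we obtain $x^{j-1}$ from $x^j$ by resampling
$\Lambda_j$ according to $w_{H_{j-1}}$. We write $\Prob^*$ for the
resulting law of the graph, the times, and the path.

The planted pair is a configuration model with types $(s,y)$ and classes
$(c,a)$. It therefore converges locally in probability to $T$ with its
Markov field. Stirling's formula gives, uniformly over the planted pairs,
\begin{equation}\label{eq:planted}
 \frac{\Prob^*(G,x)}{\Prob(G)}
 =\exp\Bigl(-N\sum_s\lambda_sH(\mu_s)+\frac N2\sum_c\kappa_cH(\pi_c)+o(N)\Bigr)
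 =e^{o(N)}w_G(x).
\end{equation}

\subsection{The relative entropy of the two processes}

The configurations $x^{j-1}$ and $x^j$ agree outside $\Lambda_j$. Let
$Z_j^+$ and $Z_j^-$ be the sums of $w_{H_j}$ and $w_{H_{j-1}}$ over the
spins in $\Lambda_j$, with this common outside configuration held fixed.
Under $\Prob^*$, we have $w_{H_j}(x^j)>0$ for every $j$, so both sums are
positive. The forward step has probability $w_{H_j}(x^j)/Z_j^+$, and the
backward step has probability $w_{H_{j-1}}(x^{j-1})/Z_j^-$. In the ratio
of the path probabilities the weights telescope, and we obtain
\begin{equation}\label{eq:ratio}
 \frac{\mathrm d\Prob^*}{\mathrm d\Prob}
 =\frac{\Prob^*(G,x^n)}{\Prob(G)\,w_{H_n}(x^n)}
       \prod_{j=1}^n\frac{Z_j^+}{Z_j^-}.
\end{equation}
By \eqref{eq:planted}, the first factor is at most $e^{o(N)}\pi_*^{-U}$,
where $U$ is the number of unusable edges.

Each ratio $Z_j^+/Z_j^-$ takes finitely many values, and it is a local
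function of the planted pair and of the randomness in the backward
process. We index it by its edge and apply local convergence to get
\begin{equation}\label{eq:localsum}
 \lim_{N\to\infty}\frac1N\E^*\sum_{j=1}^n\log\frac{Z_j^+}{Z_j^-}
 =\frac12\,\E\sum_{e\ni o}\one\{e\text{ is usable}\}\log\frac{Z_e^+}{Z_e^-}.
\end{equation}
On the right, the backward process runs on $T$ and starts from the Markov
field.

\begin{lemma}\label{lem:info}
The right side of \eqref{eq:localsum} is at most $\epsilon_L/2$.
\end{lemma}

\begin{proof}
We condition on $T$ and the times. Let $T_k$ be the spanning forest
formed by the usable edges with time at most $k$. We claim that, just
before the edges with time $k$ are removed, the spins at the ports of any
one component of $T_k$ have the same law as in the Markov field. We make
no claim about the joint law of different components.

The claim holds for $k=M$. Suppose that it holds for $k$. By restriction,
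the spins on a component of $T_{k-1}$ have the required law before the
resampling. The block of an edge with time $k$ has two halves, which lie
in different components of $T_{k-1}$. By \eqref{eq:weight}, the halves
are resampled independently. Each is resampled from the conditional law
of the Markov field given the rest of its own component. The halves
inside one component are disjoint and nonadjacent, so these updates
preserve the law on that component. This proves the claim for $k-1$.

Now let $e$ be usable with time $k$. Let $Y$ and $Y'$ be the spins on the
edges of $T_{k-1}$ that leave the two halves of its block. They lie in
the component of $e$ in $T_k$, so their joint law $\mu$ with $x_e$ is
that of the Markov field. The weights $w_{H_j}$ and $w_{H_{j-1}}$ differ
only in the factor of $e_j$. Hence
\[
 \frac{Z_e^+}{Z_e^-}
 =\sum_{a:\,\pi_e(a)>0}\frac{\mu(x_e=a\mid Y)\,\mu(x_e=a\mid Y')}{\pi_e(a)}
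 =\frac{\mu(Y,Y')}{\mu(Y)\mu(Y')},
\]
where we used that $Y$ and $Y'$ are independent given $x_e$. The
conditional expectation of the logarithm is
$I_T(Y;Y')\le I_T(x_e;Y)$. The edges carrying $Y$ belong to
$\partial_Le$, and the lemma follows from \eqref{eq:epsL}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lucky}]
By \eqref{eq:ratio}, \eqref{eq:localsum} and Lemma~\ref{lem:info},
\[
 \limsup_{N\to\infty}\frac1N\KL(\Prob^*\,|\,\Prob)
    \le\frac{\epsilon_L}2+O(1/M).
\]
We choose $M$ so that the right side is less than $\epsilon$. Under
$\Prob^*$, the final configuration $x^n$ is the planted one, and all but
$o(N)$ balls of any fixed radius are trees, in probability. For each
$\delta>0$, there is therefore an event $A_N$, determined by $(G,x^n)$,
such that $\Prob^*(A_N)\to1$ and such that $A_N$ implies
$\tv{\rho_N^r-\rho}\le\delta$ for the forward algorithm. The data
processing inequality gives
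\[
 \Prob^*(A_N)\log\frac1{\Prob(A_N)}\le\KL(\Prob^*\,|\,\Prob)+\log2,
\]
which proves \eqref{eq:lucky}.
\end{proof}

\subsection{Completion of the argument}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $r$ and $0<\delta<1/4$. We choose $\Delta\ge2$ so that all vertices
of $B_r$ have degree at most $\Delta$ with probability greater than
$1-\delta$. We then choose $\epsilon>0$ with
$3\Delta^{r+2}\epsilon^{1/4}<\delta$, and $L$ with
$\epsilon_L<\epsilon/2$. We reduce to Proposition~\ref{prop:lucky} in two
steps.

First, we make $\mu_v$ a function of the type. Given $h$, let the new
type of a vertex be its ball of radius $h+1$. Let the new class of a port
be the ordered pair of the two branches at its edge, each cut at depth
$h$. The new type determines the new classes of the ports. Given the new
class, the two branches continue independently by the original branching
rule. Hence $T$, with the new types, is again a tree of the kind defined
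in Section~\ref{sec:trees}; compare \cite{BC}.

By martingale convergence, $\mu_v$ and $\pi_e$ are almost sure limits, as
$h\to\infty$, of laws $\widetilde\mu_v^h$ and $\pi_e^h$ that depend only
on the new type and on the new pair of classes, respectively. We pass
each coordinate of $\widetilde\mu_v^h$ independently through an optimal
coupling of its marginal with $\pi_e^h$. The resulting laws $\mu_v^h$ are
consistent along edges, depend only on the new type, and still converge
to $\mu_v$. On a finite subtree, the law of a Markov field is continuous
in the laws at its vertices. By dominated convergence, we can fix $h$ so
that the new field has $\epsilon_L<\epsilon/2$ and its law on $B_r$ is
within $\delta$ of the original one.

Second, we choose a finite set of new types, all of degree at most
$\Delta$, which contains every type in $B_r$ with probability greater
than $1-2\delta$. We delete the vertices of all other types, and we add
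to the type of each remaining vertex the set of its ports that lead to
remaining vertices. The ports lead to remaining vertices independently,
with probabilities that depend only on their classes. Conditionally on
the root remaining, its component is therefore a tree as in
Section~\ref{sec:trees} with finitely many types. Restricting the field
to this component does not increase the terms in \eqref{eq:epsL}, and the
conditioning multiplies their expectation by at most two. The restricted
field thus has $\epsilon_L<\epsilon$.

By Proposition~\ref{prop:lucky} and Theorem~\ref{thm:amplify}, a local
algorithm on the component reproduces this field on the ball of radius
$r$ to within $\delta$. The new types and the deletions are computed
locally, so this is also a local algorithm on $T$, with a default spin on
the deleted edges. The ball in the component is all of $B_r$ except on an
event of probability less than $2\delta$. The total error is at most
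$6\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Attainability is preserved by the maps $\varphi$ and by limits, so one
direction follows from Theorem~\ref{thm:main}. Conversely, consider a
local algorithm of radius $R$. Let $x_e$ record the types, port numbers
and seeds within distance $R$ of either endpoint of $e$. This takes
finitely many values and determines the output at $e$. Given $T$ and
$x_e$, the variables on each side of $e$ are functions of the unrecorded
seeds on that side, so $x$ is a Markov field. Given $T$, the variable
$x_e$ is independent of $(x_f)_{f\in\partial_Le}$ when $L>2R+1$, so this
field is non-reconstructible.
\end{proof}

\section{From approximate to exact solutions}\label{sec:exact}

We work with the models of Theorem~\ref{thm:exact}, and the root of $T$
is now a variable. These models satisfy $(q-1)(K-1)\ge2$, and they have
the following property.
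\begin{equation}\label{eq:flip}
 \text{Changing any one variable of a violated clause satisfies that clause.}
\end{equation}

\subsection{Frozen variables}

Consider a branch that starts at a variable $v$, with the cavity law in
which $\sigma_v$ has distribution $m_{v\to e}$. We call $v$
\emph{$\ell$-frozen} if every assignment that satisfies the clauses in
the first $\ell$ generations, and agrees with $\sigma$ on the variables
of generation $\ell$, gives $v$ the value $\sigma_v$. Let $z_\ell$ be the
probability of this event, averaged over the branch. Let $y_\ell$ be the
corresponding probability for the root of $T$.

\begin{lemma}\label{lem:frozen}
If the cavity field is non-reconstructible, then $z_\ell\to0$. If
$z_\ell\to0$, then $y_\ell\le\exp(-c\,2^\ell)$ for some $c>0$ and all
large $\ell$.
\end{lemma}

\begin{proof}
If $v$ is $\ell$-frozen, then the variables of generation $\ell$
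determine $\sigma_v$. Given the tree, the law of $\sigma_v$ has full
support. Non-reconstruction therefore implies that the conditional
probability of freezing tends to zero almost surely. The cavity law
differs from the restriction of the field to the branch only by a
reweighting of $\sigma_v$. Dominated convergence gives $z_\ell\to0$.

Suppose that $v$ is $(\ell+1)$-frozen. Then each of the other $q-1$
values is excluded by a child clause. By \eqref{eq:flip}, all $K-1$
children of such a clause are $\ell$-frozen, and different values are
excluded by different clauses. Given the tree and $\sigma_v=a$, the
subtrees of different clauses are independent. The children of a clause
$f$ have the product of their cavity laws, reweighted by
$\psi_f/\widehat m_{f\to v}(a)$. For coloring,
$\widehat m_{f\to v}(a)=1-q^{1-K}\ge1/2$. For $K$-sat, the clause can
exclude the other value only if $a$ satisfies it, and then
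$\widehat m_{f\to v}(a)=1$.

The branches below the children are independent, and each cavity law
depends only on its own branch. The expected number of $(q-1)$-tuples of
distinct child clauses is at most $d^{q-1}$. Therefore
\[
 \max(z_{\ell+1},y_{\ell+1})\le\bigl(2d\,z_\ell^{K-1}\bigr)^{q-1}
    \le(2d)^{q-1}z_\ell^2,
\]
and the second assertion follows by iteration.
\end{proof}

\subsection{The repair step}

We need a standard sparsity estimate with explicit dependence on its
parameter.

\begin{lemma}\label{lem:sparse}
There is a constant $C=C(d,K)$ such that, for each $\alpha\in(0,1]$, the
following holds with high probability. Every set of $k\le e^{-C/\alpha}N$
vertices of the factor graph spans at most $(1+\alpha)k$ edges.
\end{lemma}

\begin{proof}
In the Poisson model, we condition on the number of clauses. In the
regular model, we use the configuration model, which is simple with
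probability bounded away from zero. For a constant $C_0\ge1$, we may
assume that there are at most $C_0N$ vertices, and that any $j\le N/2$
given pairs are all edges with probability at most $(C_0/N)^j$. Let
$j=\lceil(1+\alpha)k\rceil$ and $C_1=(eC_0)^3$. For $k\le N/(2C_1)$, the
expected number of sets of size $k$ that span at least $j$ edges is at
most
\[
 \Bigl(\frac{eC_0N}k\Bigr)^k\Bigl(\frac{eC_0k}N\Bigr)^j
   \le\bigl(C_1(k/N)^\alpha\bigr)^k .
\]
We take $C=\log(2C_1)$. In the stated range, each term is at most
$2^{-k}$ and tends to zero for fixed $k$, so the sum over $k$ tends to
zero.
\end{proof}

\begin{proposition}[Repair]\label{prop:repair}
Suppose that the cavity field is attainable and $z_\ell\to0$. Then a
polynomial-time algorithm finds a satisfying assignment with high
probability.
\end{proposition}

\begin{proof}
Given $L\ge1$, let $m=4L+4$, $\alpha=1/(2m)$, and
$\gamma=e^{-C/\alpha}/(4m)$. Since $\gamma$ decays only exponentially in
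$L$, Lemma~\ref{lem:frozen} allows us to fix $L$ with $y_L<\gamma/2$.

We run a local algorithm that approximates the field, and let $\sigma_v$
be the spin of the first edge of $v$, or any value if $v$ is isolated.
Distances below are taken in the factor graph. We call a variable $v$
\emph{good} if the following conditions hold.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item Its ball of radius $2L$ is a tree, and $\sigma$ satisfies all
clauses in this ball.
\item Some assignment $\sigma^v$ of the ball satisfies these clauses,
agrees with $\sigma$ at distance $2L$, and differs from $\sigma$ at $v$.
\end{enumerate}
Let $S_0$ be the set of variables that are not good. If the local
algorithm is accurate enough on balls of radius $2L+1$, then
$|S_0|\le g:=\lceil\gamma N\rceil$ with high probability. We assume this
bound and the conclusion of Lemma~\ref{lem:sparse}.

An \emph{ear} of a vertex set $S$ is a path whose endpoints lie in $S$,
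and may coincide, and whose interior is nonempty and disjoint from $S$.
Starting from $S=S_0$, we add ears of length at most $m$ for as long as
possible. Each step adds at most $m-1$ vertices, and at least one more
edge than vertices. After $2g$ steps, we would have
$|S|<2mg\le e^{-C/\alpha}N$, and $S$ would span at least
$|S|+g>(1+\alpha)|S|$ edges. The process must therefore stop earlier. The
final set $S$ has no ear of length at most $m$, and
Lemma~\ref{lem:sparse} applies to all of its subsets.

We first satisfy the clauses whose variables all lie in $S$. These
clauses belong to $S$, since there is no ear of length two. If $j$ of
them have all their variables in a nonempty set $W$ of variables of $S$,
then $Kj\le(1+\alpha)(|W|+j)$. The average number of these clauses at a
variable of $W$ is thus at most $K(1+\alpha)/(K-1-\alpha)$. Since
$\alpha\le1/16$, this is less than $3$ for $K=2$ and less than $2$ for
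$K\ge3$. In every case, some variable of $W$ belongs to at most $q-1$ of
them. We remove such variables successively and assign new values in the
reverse order. By \eqref{eq:flip}, a clause excludes at most one value,
so this is always possible.

Next, call a clause a \emph{border clause} if it has variables both
inside and outside $S$. Let $F$ be the factor graph with $S$ and the
border clauses removed. All variables of $F$ are good, so $\sigma$
satisfies all clauses of $F$. For each border clause $e$, we choose one
of its variables $w_e\notin S$, and let $D_e$ be the ball of radius $2L$
around $w_e$ in $F$.

The sets $D_e$ are pairwise disjoint. Otherwise, a path in $F$ of length
at most $4L$ would join $w_e$ to $w_f$ for some $f\ne e$. Extending it
through $e$ and $f$ until it reaches $S$ would give an ear of length at
most $m$. For the same reason, $D_e$ contains no variable of another
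border clause. It contains no variable of $e$ other than $w_e$, because
the ball around $w_e$ is a tree.

For each border clause $e$ that is now violated, we replace $\sigma$ by
$\sigma^{w_e}$ on $D_e$. This changes exactly one variable of $e$, so it
satisfies $e$ by \eqref{eq:flip}. It does not affect any other border
clause. A changed variable is at distance at most $2L-2$ from $w_e$.
Every clause of $F$ that contains it therefore has all its variables in
$D_e$, and is satisfied by $\sigma^{w_e}$. All clauses are now satisfied.
The assignments $\sigma^v$ are found by dynamic programming on trees, and
the ears by breadth-first search, so the running time is polynomial.
\end{proof}

Theorem~\ref{thm:exact} follows from Theorem~\ref{thm:main},
Lemma~\ref{lem:frozen}, and Proposition~\ref{prop:repair}.

\subsection{The explicit bounds}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
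(i) Sly \cite{Sly} proved that, for $\gamma<1-\log2$ and large $q$,
proper $q$-colorings of the $b$-ary tree are non-reconstructible when
$b\le q(\log q+\log\log q+\gamma)$. We take $b=d-1$ and apply
Theorem~\ref{thm:exact}.

(ii) By \cite{OAI}, the symmetric three-state broadcast process with
second eigenvalue $\theta$ is non-reconstructible on the $b$-ary tree
when $b\theta^2\le1$. For $q=3$ and $K=2$, the Potts field with
$\beta<\infty$ has $\theta\in(-1/2,0]$. It is therefore
non-reconstructible for $b=4$, and attainable by Theorem~\ref{thm:main}.
The coloring field is its limit as $\beta\to\infty$, so it is also
attainable. A variable is frozen exactly when each of the two other
colors appears on a frozen child. By inclusion--exclusion,
\[
 z_{\ell+1}=1-2(1-z_\ell/2)^4+(1-z_\ell)^4
   =z_\ell\bigl(1-(1-z_\ell)^3-z_\ell^3/8\bigr).
\]
The last factor is bounded away from one on $[0,1]$, so $z_\ell\to0$, and
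Proposition~\ref{prop:repair} applies.

(iii) The invariant hard-core Markov chain on the $d$-regular tree with
fugacity $\xi=t(1+t)^{d-1}$ has density $t/(1+2t)$. By \cite{BST}, it is
non-reconstructible when
$\xi<(\log2-o(1))\log^2d/(2\log\log d)$. We take
$\xi=\log^2d/(4\log\log d)$, for which
\[
 dt=\log d+\log\log d-\log\log\log d+O(1).
\]
We apply Theorem~\ref{thm:main} and remove both endpoints of every edge
whose endpoints are both occupied. This gives an independent set, with an
arbitrarily small loss of density. On a $d$-regular graph whose girth is
large compared with the radius of the algorithm, and with ports numbered
at random, each vertex is occupied with the same probability as on the
tree.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AC} D. Achlioptas and A. Coja-Oghlan, Algorithmic barriers from
phase transitions, \emph{Proc. FOCS} (2008).

\bibitem{AMol} D. Achlioptas and M. Molloy, The analysis of a
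list-coloring algorithm on a random graph, \emph{Proc. FOCS} (1997).

\bibitem{AL} D. Aldous and R. Lyons, Processes on unimodular random
networks, \emph{Electron. J. Probab.} 12 (2007).

\bibitem{BST} N. Bhatnagar, A. Sly, and P. Tetali, Reconstruction
threshold for the hardcore model, \emph{Proc. APPROX--RANDOM} (2010).

\bibitem{BC} C. Bordenave and P. Caputo, Large deviations of empirical
neighborhood distribution in sparse random graphs, \emph{Probab. Theory
Related Fields} 163 (2015).

\bibitem{Bowen} L. Bowen, The ergodic theory of free group actions:
entropy and the $f$-invariant, \emph{Groups Geom. Dyn.} 4 (2010).

\bibitem{BH} G. Bresler and B. Huang, The algorithmic phase transition of
random $k$-SAT for low degree polynomials, \emph{Proc. FOCS} (2021).

\bibitem{BRS} L. Budzynski, F. Ricci-Tersenghi, and G. Semerjian, Biased
measures for random constraint satisfaction problems, \emph{J. Stat.
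Mech.} (2019).

\bibitem{CO} A. Coja-Oghlan, A better algorithm for random $k$-SAT,
\emph{SIAM J. Comput.} 39 (2010).

\bibitem{Crooks} G. E. Crooks, Nonequilibrium measurements of free energy
differences for microscopically reversible Markovian systems, \emph{J.
Stat. Phys.} 90 (1998).

\bibitem{Diaz} J. D\'iaz, A. C. Kaporis, G. D. Kemkes, L. M. Kirousis,
X. P\'erez, and N. Wormald, On the chromatic number of a random
$5$-regular graph, \emph{J. Graph Theory} 61 (2009).

\bibitem{Eft} C. Efthymiou, A simple algorithm for sampling colorings of
$G(n,d/n)$ up to the Gibbs uniqueness threshold, \emph{SIAM J. Comput.}
45 (2016).

\bibitem{GS} D. Gamarnik and M. Sudan, Limits of local algorithms over
sparse random graphs, \emph{Ann. Probab.} 45 (2017).

\bibitem{GDKZ} D. Ghio, Y. Dandi, F. Krz\k{a}ka\l a, and L. Zdeborov\'a,
Sampling with flows, diffusion, and autoregressive neural networks from a
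spin-glass perspective, \emph{Proc. Natl. Acad. Sci. USA} 121 (2024).

\bibitem{KM} Y. Kanoria and A. Montanari, Majority dynamics on trees and
the dynamic cavity method, \emph{Ann. Appl. Probab.} 21 (2011).

\bibitem{Kramer} G. Kramer, \emph{Directed information for channels with
feedback}, Ph.D. thesis, ETH Z\"urich (1998).

\bibitem{KK} F. Krz\k{a}ka\l a and J. Kurchan, Landscape analysis of
constraint satisfaction problems, \emph{Phys. Rev. E} 76 (2007).

\bibitem{KMRSZ} F. Krz\k{a}ka\l a, A. Montanari, F. Ricci-Tersenghi,
G. Semerjian, and L. Zdeborov\'a, Gibbs states and the set of solutions
of random constraint satisfaction problems, \emph{Proc. Natl. Acad. Sci.
USA} 104 (2007).

\bibitem{LW} J. Lauer and N. Wormald, Large independent sets in regular
graphs of large girth, \emph{J. Combin. Theory Ser. B} 97 (2007).

\bibitem{Luczak} T. \L uczak, A note on the sharp concentration of the
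chromatic number of random graphs, \emph{Combinatorica} 11 (1991).

\bibitem{Lyons} R. Lyons, Factors of IID on trees, \emph{Combin. Probab.
Comput.} 26 (2017).

\bibitem{MM} M. M\'ezard and A. Montanari, Reconstruction on trees and
spin glass transition, \emph{J. Stat. Phys.} 124 (2006).

\bibitem{MS} A. Montanari and G. Semerjian, Rigorous inequalities between
length and time scales in glassy systems, \emph{J. Stat. Phys.} 125
(2006).

\bibitem{NSZ} D. Nam, A. Sly, and L. Zhang, Ising model on trees and
factors of IID, \emph{Comm. Math. Phys.} 389 (2022).

\bibitem{OAI} OpenAI, The exact reconstruction threshold for the
three-state symmetric channel, preprint, September 25, 2026,
\texttt{github.com/openai/math}.

\bibitem{MPnew} D. Panchenko, The \MP\ formula, arXiv:2610.39545 (2026).

\bibitem{MPPotts} D. Panchenko, The \MP\ formula for diluted Potts
models, arXiv:2611.20345 (2026).

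\bibitem{RV} M. Rahman and B. Vir\'ag, Local algorithms for independent
sets are half-optimal, \emph{Ann. Probab.} 45 (2017).

\bibitem{RS} F. Ricci-Tersenghi and G. Semerjian, On the cavity method
for decimated random constraint satisfaction problems and the analysis of
belief propagation guided decimation algorithms, \emph{J. Stat. Mech.}
(2009).

\bibitem{Sem} G. Semerjian, On the freezing of variables in random
constraint satisfaction problems, \emph{J. Stat. Phys.} 130 (2008).

\bibitem{Shearer} J. B. Shearer, A note on the independence number of
triangle-free graphs, \emph{Discrete Math.} 46 (1983).

\bibitem{Sly} A. Sly, Reconstruction of random colourings, \emph{Comm.
Math. Phys.} 288 (2009).

\bibitem{ZK} L. Zdeborov\'a and F. Krz\k{a}ka\l a, Phase transitions in
the coloring of random graphs, \emph{Phys. Rev. E} 76 (2007).

\end{thebibliography}
\end{document}
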